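# Hyperuniformity of activated random walk on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Activated random walk on an interval, driven by adding particles and losing them at the endpoints, settles at a critical density. Levine and Silvestri conjectured that its stationary state is hyperuniform, with a power saving. We prove this in dimension one, for every sleep rate: the number of particles in a typical window of length $L$ has variance at most $CL^\alpha$, with an absolute exponent $\alpha<1$. The same bound holds for the total number of particles. The proof treats the odometer as a minimal surface in a random environment and shifts the surface together with its environment, following an idea of Dembin, Elboim, Hadas and Peled.

## 1. Introduction

A random particle configuration is *hyperuniform* if the variance of the number of particles in a large region grows more slowly than the volume [TS]. Simulations indicate that stochastic sandpiles reach such states without any tuning [HL, GDM]. This work proves it for activated random walk, a standard model of self-organized criticality, in one dimension.

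### 1.1. The model

Fix a sleep rate $\lambda\in(0,\infty)$. Active particles perform independent rate-one simple random walks on $\{1,\dots,n\}$ and are removed when they leave it. An active particle that is alone at its site falls asleep at rate $\lambda$. It wakes when another particle arrives.

One step of the *driven-dissipative chain* adds an active particle and waits until all particles sleep. Let $\pi_n$ be its stationary law, and write $N(I)$ for the number of particles in $I$. We use two known results.

* **Exact sampling** [LL]. Stabilizing one active particle per site produces a sample of $\pi_n$.
* **Density** [HJJ]. The mean of $N([1,n])/n$ under $\pi_n$ converges to the critical density $\rho_c=\rho_c(\lambda)$ of the conservative model on $\mathbb Z$.

The second result serves only to identify a constant.

### 1.2. Main results

Our first result applies to every subinterval.

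**Theorem 1.1** (Density fluctuations). *There are absolute constants $\chi<1/2$ and $C,c>0$ such that for all $\lambda,n$, every interval $I\subset\{1,\dots,n\}$ and every $t\ge0$,*
$$\pi_n\big(\,|N(I)-\rho_c|I||>t|I|^\chi\,\big)\le Cn^4e^{-ct}.$$

In particular, the total number of particles has variance $O(n^{2\chi}\log^2n)$, and its mean is $\rho_cn+O(n^\chi\log n)$. Averaging over the location of the interval removes all dependence on $n$.

**Theorem 1.2** (Hyperuniformity). *There are absolute constants $\alpha<1$ and $C$ such that for all $\lambda$ and $1\le L\le n$,*
$$\frac1{n-L+1}\sum_{x=0}^{n-L}\mathbb E_{\pi_n}\big(N((x,x+L])-\rho_cL\big)^2\le CL^\alpha .$$

Levine and Silvestri conjecture that the stationary laws have an infinite-volume limit $\pi$, independent of the exhaustion [LS, §5.2]. Their hyperuniformity conjecture [LS, §8.1] states that under $\pi$ the number of particles in $[1,L]^d$ has variance $O(L^\alpha)$ for some $\alpha<d$.

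**Corollary 1.3.** *View $\pi_n$ from a uniformly chosen site. Every subsequential weak limit satisfies $\operatorname{Var}N([1,L])\le CL^\alpha$ for all $L$. If $\pi$ exists for $d=1$, then it is such a limit.*

Indeed, the first claim is Theorem 1.2 as $n\to\infty$. The second holds because the chosen site is far from both endpoints with high probability. This settles the hyperuniformity conjecture for $d=1$. We do not prove that $\pi$ exists, and our exponent is not explicit.

### 1.3. Background and comparison with previous work

*The physics literature.* Hexner and Levine [HL] observed hyperuniformity in critical absorbing states. For the Oslo model, believed to lie in the same universality class, Grassberger, Dhar and Mohanty [GDM] predict variance of order $L^{1/2}$ in one dimension. Wiese [Wie] relates this exponent to the roughness of an elastic interface at depinning.

*The mathematical literature.* Hoffman, Johnson and Junge [HJJ] proved that $\pi_n$ has density $\rho_c$, with exponential bounds on deviations of order $n$. Forien [For] gave a second proof of the convergence. The closest work is by Johnson, Junge and Meisel [JJM]. They show that subintervals down to length of order $\log n$ have density near $\rho_c$, and conjecture that the density fluctuations are governed by a critical exponent. We know of no earlier proof that the variance is $o(n)$.

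*Sources of the method.* Dembin, Elboim, Hadas and Peled [DEHP] study minimal surfaces by shifting a surface and its environment together. The law of the environment is preserved, even conditionally on the part left untouched, and the effect on the surface is explicit. Physicists call this statistical tilt symmetry; see [NF] for driven interfaces. Our main identity is its analogue for instruction stacks, with a random shift, and Proposition 2.5 is its conditional use.

Reading odometers from left to right, and the superadditivity this gives, come from the layer percolation of [HJJ]. Improving tails by subdivision, and bounding lower tails through many disjoint corridors, are techniques from last-passage percolation [GH]. In first-passage percolation, sublinear variance goes back to [BKS], and Basu, Sidoravicius and Sly [BSS] obtain a power saving for rotationally invariant models by a multiscale argument based on chaos. Our gain comes instead from comparing a lower tail with the martingale central limit theorem.

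### 1.4. Reader's guide

Section 2 presents the main identity and an auxiliary optimization problem. Section 3 makes estimates for that problem uniform over starting points. Section 4, the core of the paper, bounds its variance, and Section 5 closes an induction on scales. Section 6 proves Theorems 1.1 and 1.2. Section 7 lists open questions.

## 2. Main identity, first consequences and overview of the proof

### 2.1. Notation

Constants $C,c>0$ are absolute unless a subscript indicates otherwise. *Dyadic* means a power of two. We write $\|X\|_\psi=\inf\{a>0:\mathbb Ee^{|X|/a}\le2\}$. Sites are read from left to right and are also called *times*.

**Environment.** At each $x\in\mathbb Z$, the environment $\omega_x$ consists of columns indexed by $l\in\mathbb Z$. A column has height $g$, with $\mathbb P(g=k)=2^{-k-1}$ for $k\ge0$, and carries $g+1$ independent Bernoulli$(\lambda/(1+\lambda))$ marks. All columns are independent.

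Put $b_x(0)=0$, and let $b_x(l+1)-b_x(l)$ be the height of column $l$. The *vertices* of that column are the pairs $(l,r)$ with $b_x(l)\le r\le b_x(l+1)$, and their marks are $\xi_x(l,r)$. Let $\mathcal F_x=\sigma(\omega_y:y\le x)$.

**Tracks.** A *track* on $[x,y]$ is an integer sequence $(r_i,v_i)_{x\le i\le y}$ such that $(l_i,r_i)$ is a vertex of $\omega_i$ for $x<i\le y$, where $l_i=r_{i-1}+v_{i-1}$. Given $\sigma:\mathbb Z\to\mathbb Z$, the track is *$\sigma$-stable* if
$$\eta_i:=\sigma_i+v_i-v_{i-1}\le\xi_i(l_i,r_i)\qquad(x<i\le y).$$

In the site-wise construction of the model [Rol], each site holds an i.i.d. stack of left, right and sleep instructions. After $l$ left and $r$ right jumps, say that the site is at vertex $(l,r)$. Mark this vertex if a sleep instruction precedes the next jump. This produces the columns $l\ge0$.

Stabilize one active particle at each site of $[1,n]$, and let $l_x,r_x$ count the left and right jumps from $x$. Set $r_0=l_{n+1}=0$ and $v_x=l_{x+1}-r_x$. The result is a $1$-stable track, the *true track*, and its $\eta$ has law $\pi_n$.

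**Lemma 2.1** (Least action). *Every $1$-stable track on $[0,n]$ with $r'_0=0$ and $r'_n+v'_n=0$ satisfies $l'_x\ge l_x$ for $1\le x\le n$.*

*Proof.* The sequence $v'$ is nonincreasing. If $x$ is the first site with $l'_x<0$, then $v'_{x-1}<0$ and $r'_x\le0$. Iterating gives $r'_n+v'_n<0$, which is excluded. So the track uses only columns $l\ge0$.

Suppose some jump takes a site $x$ beyond the vertex $(l'_x,r'_x)$, and consider the first such jump. While at this vertex, the site holds at most $\eta'_x\le\xi_x(l'_x,r'_x)$ particles. So it holds one particle and the vertex is marked. That particle fell asleep before the jump and was not woken, a contradiction. ∎

### 2.2. Main identity

Fix a time $x$, an integer $h_x$ and integers $(k_i)_{i\ge x}$. Define
$$h_i=b_i(h_{i-1}+k_{i-1}),\qquad i>x,$$
so that $(h,k)$ is a track. Let column $l$ of $\omega^h_i$ be column $l+h_{i-1}+k_{i-1}$ of $\omega_i$.

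**Proposition 2.2** (Main identity). *The environment $(\omega^h_i)_{i>x}$ has the law of $(\omega_i)_{i>x}$ and is independent of $\mathcal F_x$. A sequence $(r,v)$ is a $\sigma$-stable track in $\omega^h$ if and only if $(r+h,v+k)$ is a $\sigma'$-stable track in $\omega$, where $\sigma'_i=\sigma_i-k_i+k_{i-1}$. The two tracks have the same $\eta$.*

*Proof.* The columns at site $i$ are i.i.d. and are shifted by an $\mathcal F_{i-1}$-measurable amount, which gives the first claim. The vertex $(l,r)$ of $\omega^h_i$ is the vertex $(l+h_{i-1}+k_{i-1},r+h_i)$ of $\omega_i$, with the same mark. The rest follows by substitution. ∎

### 2.3. First consequences

**Paths.** Fix $\rho\in[0,1]$. Take $\sigma_i=\lfloor\rho i\rfloor-\lfloor\rho(i-1)\rfloor$ and put $w_i=v_i+\lfloor\rho i\rfloor-\rho i$. A $\sigma$-stable track, written as $(r_i,w_i)$, is called a *path*. Thus
$$v_i=\lceil w_i\rceil,\qquad w_i-w_{i-1}=\eta_i-\rho\le\xi_i(l_i,r_i)-\rho .$$
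A *state* at time $x$ is a pair $z=(r,w)\in\mathbb Z\times(\mathbb Z-\rho x)$, a *position* and a *velocity*. A path may slow down at any time. Accordingly, a path *from* $z$ is one that starts at $(r,w')$ with $w'\le w$.

Let $G_m$ be the largest velocity at time $m$ of a path from the origin, the state $(0,0)$ at time $0$. Write $V_m\in[0,m]$ for this quantity when $\rho=0$. Proposition 2.2 gives $G_m\overset d=V_m-\rho m$.

**Copies.** Let $z_0=(r_0,w_0)$ be a state at time $x_0$. Apply Proposition 2.2 with $h_{x_0}=r_0$ and $k_{x_0+i}=\lceil w+w_0\rceil-\lceil w\rceil$, where $w\in\mathbb Z-\rho i$ is arbitrary. Then $|k_i-w_0|\le1$. Paths in the shifted environment, with time counted from $x_0$, correspond to paths in $\omega$ through
$$(r_i,w_i)\mapsto(r_i+h_{x_0+i},\,w_i+w_0).$$
Every event concerning positive times therefore has a *copy based at $(x_0,z_0)$*, with the same probability and independent of $\mathcal F_{x_0}$. Continuing an optimal path gives
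$$G_{m+m'}\ge G_m+G'_{m'},\tag{2.1}$$
where $G'_{m'}\overset d=G_{m'}$ is independent of $\mathcal F_m$.

**Lemma 2.3** (Switching). *Let $P,P'$ be paths on $[x,y]$ with $r_x\le r'_x$ and $r_y>r'_y$. Then some path from $P_x$ ends at $P'_y$, and its velocity always lies between those of $P$ and $P'$.*

*Proof.* Let $i$ be the first time with $r_i>r_i'$. Then $l_i\ge l_i'$, since otherwise $r_i\le b_i(l_i+1)\le r'_i$. Hence $\tilde w=w'_{i-1}+r'_{i-1}-r_{i-1}$ lies in $[w'_{i-1},w_{i-1}]$. Follow $P$, slow down to $\tilde w$ at time $i-1$, and follow $P'$ from time $i$. ∎

Let $\mathcal K(N,W,\Delta)$ be the event that for all $0\le x<y\le N$, all $|\beta|\le W$ and all tracks on $[x,y]$ with $|r_x|\le NW$,
$$\begin{aligned}v\le\beta+1\text{ on }[x,y)&\implies r_y\le r_x+\beta(y-x)+N\Delta,\\ v\ge\beta-1\text{ on }[x,y)&\implies r_y\ge r_x+\beta(y-x)-N\Delta.\end{aligned}$$
We call $N\Delta$ the *position error*.

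**Lemma 2.4.** *If $20\le\Delta\le W$, then $\mathbb P(\mathcal K(N,W,\Delta)^c)\le CN^2W^2e^{-c\Delta^2/W}$.*

*Proof.* By monotonicity of $b_i$, it suffices to control the recursions $\bar r_i=b_i(\bar r_{i-1}+v)$ with constant $v=\lfloor\beta\rfloor+2$ or $v=\lceil\beta\rceil-1$. The process $\bar r_i-r_x-v(i-x)$ is a martingale. Until it exceeds $N\Delta/2$ in absolute value, each increment is conditionally a sum of at most $CNW$ independent centered geometric variables. Bernstein's inequality bounds the probability that this happens by $2e^{-c\Delta^2/W}$. Sum over $x$, $r_x$ and $v$. ∎

The next statement is the main use of the identity. Fix $n$ and put $w^\circ=\lfloor\rho n\rfloor-\rho n$. A *pair at $x$* consists of

* a path $P^-$ from the origin on $[0,x]$, ending at some state $(a,w^-)$;
* a path $P^+$ on $[x,n]$, starting at $(a,w^+)$ and ending with velocity at least $w^\circ$.

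Let $T_x$ be the maximum of $w^--w^+$ over all pairs at $x$.

**Proposition 2.5.** *Given $\mathcal F_x$, the variables $T_x+w^\circ$ and $G_n$ have the same law.*

*Proof.* Let $A$ be an $\mathcal F_x$-measurable set of states at time $x$, and let $k\in\mathbb Z$. Proposition 2.2 with $h_x=0$ and $k_i\equiv k$ gives
$$\mathbb P\big(A-(0,k)\to\{w_n\ge w^\circ\}\mid\mathcal F_x\big)=\mathbb P\big(A\to\{w_n\ge w^\circ+k\}\mid\mathcal F_x\big),\tag{2.2}$$
where the arrow denotes the existence of a path. If $A$ is the set of states reached from the origin, the two events are $\{T_x\ge k\}$ and $\{G_n\ge w^\circ+k\}$. ∎

### 2.4. Overview of the proof

A small change of the environment can cause a large avalanche, so $G_n$ itself is unstable. Proposition 2.5 represents its Doob martingale through $T_x$, which is stable under changes just before $x$.

Suppose that $G_m$ fluctuated on the scale $\sqrt m$ over a long range of $m$. On most smaller scales the martingale would then look Gaussian. It would drop by $t\sqrt m$ within $m$ steps with probability $e^{-O(t^2)}$.

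On the other hand, after resampling those $m$ sites we can repair an optimal pair. The cost has two parts. The first is the luck that the pair had near $x$, which is bounded on most scales. The second is the loss in crossing a fresh block. It exceeds $t\sqrt m$ with probability at most $e^{-t^3}$, because many disjoint corridors are available. The two tail estimates are incompatible, so the fluctuations must grow more slowly.

## 3. Estimates uniform in the starting point

Sections 3 and 4 use the following induction hypothesis.

**Assumption (Fluc).** *The integer $n$ is dyadic, $\rho\in[0,1]$, $\chi\in[0.49,0.5]$, $A\ge1$, and $\|G_m\|_\psi\le s_m:=Am^\chi$ for all $1\le m\le n$.*

Applying (2.1) at the first passage time gives
$$\mathbb P\Big(\max_{k\le m}G_k>ts_m\Big)\le2\,\mathbb P\big(G_m>(t-2)s_m\big)\le Ce^{-t}.\tag{3.1}$$

For a state $z=(r,w)$ at time $x$, let $\operatorname{dev}(x,z;y)$ be the least $d\ge0$ such that, on $[x,y]$,

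* every path from $z$ has all its velocities at most $w+d$;
* some path from $z$ has all its velocities at least $w-d$.

This quantity is nondecreasing in $y$ and is at most $y-x$. Let $\mathcal E_m(u)$ be the event that $\operatorname{dev}(x,z;m)\le u$ for all $x\in[0,m]$ and all $z$ with $|r|\le20mu$ and $|w|\le20u$.

If the position error is at most $mu$, then a copy of $\mathcal E_m(u)$ based at $(x_0,z_0)$ controls all states at times $x\in[x_0,x_0+m]$ with $|w-w_0|\le20u$ and $|r-r_0-w_0(x-x_0)|\le19mu$.

**Lemma 3.1** (Assuming (Fluc)). *For dyadic $m\le n$ and $t>0$, we have $p_m(t):=\mathbb P(\mathcal E_m(ts_m)^c)\le Ce^{-ct}$.*

*Proof.* Let $R$ be a large dyadic absolute constant, and let $t\ge t_0\gg R$. Put $u=ts_m$, $\delta=u/20$ and $m'=m/R$. We may assume $u<m$, since otherwise $p_m(t)=0$. Call the multiples of $m'$ in $[0,m)$ *grid times*.

At each grid time choose a net of states in $\{|r|\le70mu,\ |w|\le70u\}$, with mesh $m'\delta$ in position and $\delta$ in velocity. There are at most $CR^2$ net states in total. Suppose that:

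1. The event $\mathcal K(2m,100u,\delta/(8R))$ holds, so the position error is $m'\delta/4$.
2. The copy of $\mathcal E_{2m'}(\delta)$ based at each net state holds.
3. From each net state, no path gains more than $\delta$ in velocity before time $m$, and some path reaches time $m$ with total loss at most $\delta$.

For large $R$ we have $\delta\ge2ts_{2m'}$. Since $u\ge tm^{0.49}$, Lemma 2.4, (Fluc) and (3.1) show that these events fail with total probability at most $CR^2p_{2m'}(2t)+Ce^{-c_1t}$. We show that they imply $\mathcal E_m(u)$. Induction on $m$ then gives $p_m(t)\le e^{-c_1t/2}$ for $t\ge t_0$.

*Step 1: gains.* Let $z=(r,w)$ be a state at time $x\in[x_1,x_1+m')$, where $x_1$ is a grid time, with $|r|\le50mu$ and $|w|\le50u$. By (2), a path $P$ from $z$ has velocities at most $w+\delta$ until time $x_1+2m'$. Choose a net state $(r',w')$ at time $x_1$ with
$$7\delta\le w'-w\le8\delta,\qquad 2m'\delta\le r-r'-w'(x-x_1)\le3m'\delta .$$
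By (2), some path $P'$ from it keeps its velocity within $\delta$ of $w'$ until time $x_1+2m'$.

At time $x$, the position of $P'$ lies in $[r-4.25m'\delta,\,r]$. At time $x+m'$ it is at least $r+m'(w+1.5\delta)$, while that of $P$ is at most $r+m'(w+1.25\delta)$. By Lemma 2.3, $P$ agrees from time $x+m'$ on with a path from the net state. By (3), its velocities up to time $m$ are at most $w+9\delta$.

*Step 2: losses.* Now let $|r|\le20mu$ and $|w|\le20u$. Choose $P$ from $z$ with velocities within $\delta$ of $w$ until time $x_1+2m'$. We are done if this time is at least $m$.

Otherwise choose a net state at time $x_1+m'$ that lies above $P$ by at most $m'\delta$ and has velocity in $[w-5\delta,w-4\delta]$. By (3), some path $P''$ from it has velocities at most $w-3\delta$ and final velocity at least $w-6\delta$.

The velocity of $P''$ never drops below $w-17\delta$. Indeed, at the first such time its position would be at most $50mu$ in absolute value. The rest of $P''$ would be a path from a state with velocity in $[w-17\delta,w-16\delta]$, and Step 1 would bound its final velocity by $w-7\delta$.

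Finally, $P$ is strictly above $P''$ at time $x_1+2m'$. Switching gives a path from $z$ with all velocities at least $w-17\delta\ge w-u$. ∎

The first-time argument of Step 2 also gives the following fact.

**Confinement.** *Let $u\ge20$, and suppose $\mathcal E_m(u)\cap\mathcal K(m,100u,u)$ holds. Consider a path within $[0,m]$ that starts with $|r|\le7mu$ and $w\le5u$. Its velocities are at most $6u$. If one of them is below $-ku$, where $2\le k\le12$, then all later ones are at most $-(k-2)u$.*

**Lemma 3.2** (Assuming (Fluc)). *For every $\Theta>0$, we have $\mathbb Ee^{\Theta|G_n|/s_n}\le C_\Theta$.*

*Proof.* Let $D$ and a dyadic $R$ be large in terms of $\Theta$. We may assume $n\ge R$. By (2.1), $\mathbb Ee^{-G_n/s_{n/R}}\le2^R$, which handles the lower tail.

For $t\ge1$ put $u=Dts_n$. Outside an event of probability $Ce^{-cDt}$, confinement keeps an optimal path in $\{|r|\le5nu,\ |w|\le4u\}$. Let $Z_ks_{n/R}$ be the maximum of $\operatorname{dev}(kn/R,z;(k+1)n/R)$ over this region. The variables $Z_0,\dots,Z_{R-1}$ are independent. Covering the region by $C(DtR)^2$ boxes, Lemma 3.1 gives $\mathbb Ee^{cZ_k}\le C(DtR)^2$. Hence
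$$\mathbb P(G_n>ts_n)\le Ce^{-cDt}+(CDtR)^{2R}e^{-ctR^\chi}\le C_\Theta e^{-2\Theta t}.\qquad∎$$

## 4. A gain in the variance

**Proposition 4.1.** *For every $\varepsilon>0$ there are $\chi_0<1/2$ and $n_0$ such that (Fluc), with $\chi\ge\chi_0$ and $n\ge n_0$, implies $\operatorname{Var}G_n\le\varepsilon s_n^2$.*

Throughout this section $J$ is a large integer, $M=2^J$, and $\chi$ satisfies $M^{1/2-\chi}\le2$. Set
$$m_j=2^{j-J}n,\qquad \hat s_j=s_{m_j}\quad(0\le j\le J),\qquad u=Ms_n .$$
We fix $J$ and let $n\to\infty$. All $o(1)$ terms refer to this limit and are uniform in $A,\rho,\chi,\lambda$. The constants $C,c$ do not depend on $J$.

The event $\mathcal K_*=\mathcal K(2n,s_n^{1.1},s_n^{0.9})$ has probability $1-o(1)$, and its range includes every track considered below. Its position error is $o(ns_n)$. This is negligible on every scale that is a fixed fraction of $n$. Call a state *central* if $|r|\le8nu$ and $|w|\le8u$.

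### 4.1. Crossing a fresh block

Let $z=(r,w)$ be a central state at time $x_0\ge0$, and let $m_0\le m\le n-x_0$. Define $\Xi=\Xi_m(x_0,z)$ as the least $t\ge1$ for which some path from $z$ reaches, at time $x_0+m$, a state $(r',w')$ with
$$w'\ge w-ts_m,\qquad r+m(w-ts_m)\le r'\le r+mw .$$
It depends only on the sites in $(x_0,x_0+m]$.

**Lemma 4.2.** *There is an absolute $t_0$ such that $\mathbb P(\Xi>t)\le e^{-t^3}+o(1)$ for integers $t_0\le t\le M$.*

*Proof.* Count time from $x_0$. Measure velocities relative to $w$, and positions relative to the line through $z$ with slope $w$.

*Step 1: corridors.* Let $\mu\le n/2$ be a fixed dyadic fraction of $n$, let $\tau$ be large, and put $d=\tau s_\mu$. Let $0\le U\le CMs_n$. We claim that, with probability at least $1-e^{-c\tau^{3.4}}-o(1)$, some path on $[0,2\mu]$ starts at a position in $[0,\mu d]$ and has all its velocities in $[-U-3d,-U-2d]$.

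Choose a dyadic $R\in[\tau^{1.7},2\tau^{1.7}]$ and split $[0,2\mu]$ into $R$ pieces of length $\mu'=2\mu/R$. Set
$$\delta=\frac d{20R},\qquad H=\lceil10\mu'\delta\rceil,\qquad\beta_j=-U-2d-8\delta(j+1)\quad(0\le j<R).$$
Let $k$ be the integer sequence equal to $\lceil w+\beta_j\rceil$ on piece $j$. Let $h^i$ be the track of Section 2.2 with these velocities and initial position $r+iH$.

The $i$th *corridor* consists, at each site $y$, of the columns in
$$[\,h^i_{y-1}+k_{y-1},\ h^{i+1}_{y-1}+k_{y-1}\,).$$
Given the earlier sites, different corridors use disjoint sets of columns. The next width of a corridor is the total height of its own columns. Hence the corridors, each recentered by its track $h^i$, are independent.

Let $E_i$ be the event that some path with velocities in the required range starts in $[h^i_0,h^{i+1}_0)$ and uses only columns of corridor $i$. The events $E_i$ are independent, and at least $R^2/2$ corridors start within $[0,\mu d]$. It remains to show $\mathbb P(E_i)\ge1/2$.

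On $\mathcal K_*$, the tracks $h^i$ follow translates of the polygon with slopes $\beta_j$, up to a negligible error. Start on the translate halfway between $h^i$ and $h^{i+1}$. Suppose that piece $j$ is entered at a signed distance $e$ from this translate, with $|e|\le2\mu'\delta$. Slow down to $\beta_j-e/\mu'$, rounded, and follow a path whose velocity stays within $\delta$ of that value.

The distance remains below $4\mu'\delta$, and it is at most $2\mu'\delta$ at the end of the piece. The velocities stay within $3\delta+1$ of $\beta_j$, so the next adjustment is again a slowdown. The starting state of each piece depends only on earlier sites, and $\delta/s_{\mu'}\ge c\tau^{0.13}$. By Lemma 3.1, the construction fails with probability at most $CRe^{-c\tau^{0.13}}+o(1)\le1/2$. This proves the claim.

*Step 2: reaching the corridors.* Let $\bar m\in[m,2m)$ be dyadic. For $k\ge1$ put
$$\mu_k=2^{-k}\bar m,\qquad\tau_k=2^{k/4}t,\qquad d_k=\tau_ks_{\mu_k}.$$
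Choose $K=K(t)$ so that, by Lemma 3.1, with probability at least $1-e^{-t^4}$ some path from $z$ on $[0,\mu_K]$ has velocities at least $-d_K$. Put $U_K=d_K$ and $U_{k-1}=U_k+3d_k$. Then $U_0\le Cts_m$.

Suppose we have a path from $z$ on $[0,\mu_k]$ with velocities at least $-U_k$. Step 1, with parameters $\mu_k,\tau_k,U_k$, provides a path that starts weakly above it and is strictly below it at time $\mu_k$. Switching gives a path from $z$ on $[0,\mu_{k-1}]$ with velocities at least $-U_{k-1}$.

After the step $k=1$, the path follows the last corridor path on $[\bar m/2,\bar m]$. So its position at time $m$ lies in $[-Ctms_m,0]$. The total failure probability is at most $Ce^{-ct^{3.4}}+o(1)$. Replacing $t$ by $t/C$ finishes the proof. ∎

### 4.2. The luck of an optimal pair

Fix $x\in m_0\mathbb Z\cap(0,n]$. Put $I^+_0=[x,x+m_0]$ and $I_i^+=[x+m_{i-1},x+m_i]$ for $1\le i\le J$. Let $I_i^-$ be the reflection of $I_i^+$ about $x$, intersected with $[0,x]$.

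Consider the lines $\Gamma(y)=a+\beta(y-x)$ with $a\in m_0\hat s_0\mathbb Z$, $\beta\in\hat s_0\mathbb Z$, $|a|\le8nu$ and $|\beta|\le8u$. There are at most $CM^4$ of them. For a state $(r,w)$ at time $y$, set
$$\kappa_i=\max\Big\{1,\ \frac{|r-\Gamma(y)|}{m_i\hat s_i},\ \frac{|w-\beta|}{\hat s_i}\Big\}.$$
Let $Z^\pm_i(\Gamma)$ be the least $Z\ge1$ such that every state at a time in $I_i^\pm$ with $\kappa_i\le M^5$ has deviation at most $(Z+\kappa_i^{1/4})\hat s_i$ up to the right end of $I_i^\pm$.

**Lemma 4.3.** *There is an event $\mathcal G\subset\mathcal K_*$ with $\mathbb P(\mathcal G^c)\le M^{-100}$ on which the following hold for every such $x$.*

1. *$\sum_{i=0}^JZ_i^\pm(\Gamma)\le CJ$ for every line $\Gamma$ and both signs.*
2. *Every pair attaining $T_x$ has velocities in $[-6u,6u]$, and the positions of $P^-$ are at most $7nu$ in absolute value.*

*Proof.* (1) On $\mathcal K_*$, the states with $\kappa_i\in[\kappa,2\kappa)$ are covered by $C\kappa^2$ copies of $\mathcal E_{m_i}((t+\kappa^{1/4})\hat s_i)$. Summing over dyadic $\kappa$ gives $\mathbb P(Z_i^\pm>t)\le Ce^{-ct}+o(1)$ for $t\le J^2$. Thus $\mathbb E\exp(c\min(Z^\pm_i,J^2))\le C$.

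For fixed $x$, $\Gamma$ and sign, these variables depend on disjoint sets of sites. Chernoff's bound shows that their sum exceeds $CJ$ with probability at most $M^{-200}$. When it does not, the truncation is inactive, as $J$ is large. Take a union bound.

(2) Work on $\mathcal E_n(u)\cap\mathcal K_*$, which fails with probability at most $Ce^{-cM}+o(1)$. Follow a path from the origin with loss at most $u$, and restart at time $x$ with velocity in $[u,u+1]$. This shows $T_x\ge-3u$.

Let $A'$ be the set of states at time $x$ reached by paths from the origin that drop below $-6u$. By (2.2), a pair through $A'$ with $w^--w^+\ge-3u$ is exactly as likely as a path from $A'$ to $\{w_n\ge w^\circ-\lfloor3u\rfloor\}$. Confinement rules out the latter on $\mathcal E_n(u)\cap\mathcal K_*$, so we may discard the former event as well.

Then $P^-$ has velocities in $[-6u,u]$, and $w^+\le4u$. Confinement now applies to $P^+$. ∎

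On $\mathcal G$, select an optimal pair at $x$ by a fixed rule. Let $\Gamma^\pm$ be lines of our family nearest to $(a,w^\pm)$, and put
$$Y_j(x)=\frac1{\hat s_j}\sum_{i\le j}\big(Z_i^-(\Gamma^-)+Z_i^+(\Gamma^+)\big)\hat s_i .$$
Off $\mathcal G$, use the same formula with every $Z^\pm_i$ replaced by $1$. Then $Y_j\ge1$, the product $\hat s_jY_j$ increases with $j$, and always
$$\sum_{j=0}^JY_j(x)\le CJ.\tag{4.1}$$

### 4.3. Resampling a block

**Lemma 4.4.** *Let $x_0<x$ lie in $m_0\mathbb Z\cap[0,n]$, with $m=x-x_0\in(m_j/2,m_j]$. Each $\omega\in\mathcal G$ determines a central state $z$ at time $x_0$ with the following property. If $\omega'$ agrees with $\omega$ outside $(x_0,x]$, and $\Xi=\Xi_m(x_0,z)$, computed in $\omega'$, is at most $M$, then*
$$T_x(\omega')\ge T_x(\omega)-C\big(Y_j(x;\omega)+\Xi\big)\hat s_j .$$

*Proof.* Write $s=\hat s_j$ and $Y=Y_j(x;\omega)$. A state with $\kappa_j\le\kappa\le M^3$ has $\kappa_i\le2^{(1+\chi)(j-i)}\kappa$ for $i\le j$. Since $(1+\chi)/4<\chi$, the deviations allowed for such states in $I^\pm_0,\dots,I_j^\pm$ add up to at most
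$$d(\kappa):=(Y+C\kappa^{1/4})s .$$
Consider a portion of $P^\pm$ that is adjacent to $x$, has length at most $m_j$, and has velocities within $S$ of $w^\pm$. By $\mathcal K_*$ it satisfies $\kappa_j\le S/s+3$, which is at most $M^3$ by Lemma 4.3(2). So it gains at most $d(S/s+3)$ between any two times.

*Step 1: the original pair.* Apply this to $P^-$, from the time of its smallest velocity in $[x_0,x]$ up to $x$. The oscillation $S$ of the velocity on this portion is itself a gain. Hence $S\le d(S/s+3)$, and so $S\le CYs$. Argue in the same way for $P^+$, up to the time of its largest velocity. We obtain
$$w\ge w^--CYs\ \text{ on }[x_0,x],\qquad w\le w^++CYs\ \text{ on }[x,\min(x+m_j,n)].\tag{4.2}$$

Let $(r_0,w_0)$ be the state of $P^-$ at $x_0$. Put $\bar w=(a-r_0)/m$ and $g=\max_{[x_0,x]}w-w_0$. On $[x_0,x]$ the velocities are within $S=CYs+(w_0-w^-)_++g$ of $w^-$, and $g\le d(S/s+3)$. With $\mathcal K_*$, this gives, for any $\theta>0$,
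$$\bar w\ge w^--CYs,\qquad\bar w-w_0\le C_\theta Ys+\theta(w_0-w^-)_+ .\tag{4.3}$$

*Step 2: the new left path.* Let $z=(r_0,\tilde w)$, where $\tilde w$ is the largest velocity at time $x_0$ not exceeding $\min(w_0,\bar w)$. Follow $P^-$ until $x_0$, and then follow the path in the definition of $\Xi$. This is a path in $\omega'$. It ends at a state $(a',w')$ with
$$w'\ge\tilde w-\Xi s,\qquad0\le a-a'\le m\big((\bar w-w_0)_++2\Xi s\big).$$

*Step 3: the new right path.* Put $K=C_2\big(Y+(a-a')/(m_js)\big)$, with $C_2$ a large absolute constant. Note that $K\le CM^2$. Start at position $a'$ with velocity $w^++Ks$, rounded up. In each of $I^+_0,\dots,I^+_j$, follow a path that realizes the allowed deviation.

Inductively, this path keeps $\kappa_j\le3K$, and its velocity changes by at most $d(3K)\le Ks/4$ in total. By (4.2), it is faster than $P^+$ by at least $Ks/2$. Therefore it either reaches time $n$ with velocity at least $w^\circ$, or is strictly above $P^+$ at time $x+m_j\le n$. In the second case we switch to $P^+$.

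Either way we have a pair in $\omega'$, and
$$T_x(\omega)-T_x(\omega')\le w^--\min(w_0,\bar w)+C_2(\bar w-w_0)_++C(Y+\Xi)s .$$
If $\bar w\le w_0$, use the first bound in (4.3). Otherwise use the second with $\theta=1/C_2$, together with $(w^--w_0)_+\le CYs$. ∎

Let $\Phi_x=\mathbb E[G_n\mid\mathcal F_x]$. Below, "err" denotes a nonnegative random variable whose $L^4$ norm is at most $M^{-10}\hat s_0$.

**Corollary 4.5.** *Let $x_0<x$ lie in $m_0\mathbb Z\cap[0,n]$. If $x-x_0\le m_j$, then*
$$\Phi_x-\Phi_{x_0}\le C\hat s_j\,\mathbb E[Y_j(x)\mid\mathcal F_x]+\mathrm{err}.\tag{4.4}$$
*If $x-x_0=m_j$, then*
$$\Phi_x-\Phi_{x_0}\ge-C\hat s_j\big(\mathbb E[Y_j(x)\mid\mathcal F_{x_0}]+\Xi^*\big)-\mathrm{err},\tag{4.5}$$
*where $0\le\Xi^*\le M$ and $\mathbb E[(\Xi^*-t)_+\mid\mathcal F_{x_0}]\le2e^{-t^3}+o(1)$ for integers $t\ge t_0$.*

*Proof.* Obtain $\omega'$ from $\omega$ by resampling $(x_0,x]$. By Proposition 2.5,
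$$\Phi_x-\Phi_{x_0}=\mathbb E[T_x(\omega)-T_x(\omega')\mid\mathcal F_x],\qquad\|T_x\|_8\le Cs_n .$$
By Hölder's inequality, the events where Lemma 4.4 does not apply contribute only an err term.

For (4.4), apply Lemma 4.4 at the scale of $x-x_0$. Lemma 4.2 gives $\mathbb E[\min(\Xi,M)\mid\omega]\le C$, and $\hat s_jY_j$ increases with $j$.

For (4.5), exchange the roles of $\omega$ and $\omega'$. The state $z$ and the variable $Y_j(x;\omega')$ are now independent of the block of $\omega$. Take $\Xi^*=\mathbb E[\min(\Xi,M)\mathbf 1_{\{\omega'\in\mathcal G\}}\mid\mathcal F_x]$, and use Jensen's inequality and Lemma 4.2. ∎

### 4.4. Proof of Proposition 4.1

Write $\mathcal H_i=\mathcal F_{im_0}$ and $D_i=(\Phi_{im_0}-\Phi_{(i-1)m_0})/\hat s_0$ for $1\le i\le M$. Corollary 4.5 with $j=0$ and (4.1) give $\|(|D_i|-CJ)_+\|_4\le M^{-9}$.

Truncate $D_i$ at $\pm CJ$ and subtract the conditional mean. This gives martingale differences $X_i$ with $|X_i|\le B:=2CJ$ and $\|X_i-D_i\|_4\le2M^{-9}$. Set $X_i=0$ for other $i\in\mathbb Z$, and define
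$$S_i=\sum_{k\le i}X_k,\qquad q_i=\mathbb E[X_i^2\mid\mathcal H_{i-1}],\qquad\bar f=\frac1M\sum_i\mathbb Eq_i .$$
Since $2^{j/2-1}\le\hat s_j/\hat s_0\le2^{j/2}$, we have $\bar f\le C$, and it suffices to show that $\bar f$ is small. The bounds (4.4) and (4.5) hold for increments of $S$, with $2^{j/2}$ in place of $\hat s_j$ and errors of $L^4$ norm at most $M^{-7}$.

For the window $(i-2^j,i]$, put
$$W_{j,i}=2^{-j/2}(S_i-S_{i-2^j}),\qquad Q_{j,i}=2^{-j}\!\!\sum_{i-2^j<k\le i}\!\!q_k,\qquad f_{j,i}=\mathbb E[Q_{j,i}\mid\mathcal H_{i-2^j}].$$
Write $\langle F\rangle=M^{-1}\sum_i\mathbb EF_i$, where the sum runs over $1\le i\le 2M$. Then $\langle f_j\rangle=\bar f$ for every $j\le J$.

*Step 1: third moments.* Taylor's formula gives
$$(y+X)_+^3\le y_+^3+3y_+^2X+3(y_++|X|)X^2 .$$
Sum this along each window and use (4.4):
$$\langle(W_j)_+^3\rangle\le\frac CM\sum_{k=1}^M\mathbb E\Big[q_k\big(\mathbb E[Y_j((k-1)m_0)\mid\mathcal H_{k-1}]+2^{-j/2}B\big)\Big]+\frac1M .$$
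Here we set $Y_j(0)=0$. By (4.1), $\sum_{j\le J}\langle(W_j)_+^3\rangle\le CJ$.

*Step 2: choosing a scale.* Let $\phi(y)=(1+y)\log(1+y)$, $e_j=\langle\phi(f_j)\rangle$ and $p=\lceil6\log_2J\rceil$. Split a window into $2^p$ equal parts, and let $g_{j,i}$ be the average of $f_{j-p}$ over these parts. Then $\mathbb E[g_{j,i}\mid\mathcal H_{i-2^j}]=f_{j,i}$. As $\phi''(y)=1/(1+y)$, convexity gives
$$e_{j-p}-e_j\ge\frac12\Big\langle\frac{(g_j-f_j)^2}{1+g_j+f_j}\Big\rangle.\tag{4.6}$$
Also $0\le e_j\le e_0\le C\log J$, because $q_i\le B^2$. Hence $\sum_{j\ge p}(e_{j-p}-e_j)\le Cp\log J$.

By Markov's inequality in $j$, Step 1 and (4.1), some $j\in[J/4,J/2]$ satisfies
$$e_{j-p}-e_j\le\frac{C\log^2J}J,\qquad\langle(W_j)_+^3\rangle\le C,\qquad\frac1M\sum_{i=1}^M\mathbb EY_j(im_0)\le C.\tag{4.7}$$
Fix this $j$ and drop it from the notation. The difference $g_i-Q_i$ is an average of $2^p$ martingale differences bounded by $B^2$, so its $L^2$ norm is at most $C/J$. With (4.6) and Cauchy–Schwarz, we get $\langle|Q-f|\rangle\le J^{-1/3}$.

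*Step 3: Gaussian windows.* Call a window *steady* if it lies in $(0,M]$ and
$$\mathbb E\big[\,|Q_i-f_i|\ \big|\ \mathcal H_{i-2^j}\big]\le J^{-1/6}f_i .$$
The other windows contribute at most $J^{-1/6}+CB^2M^{-1/2}$ to $\bar f$.

Fix $\theta\in(0,1)$. On steady windows with $f_i\ge\theta$, the conditional law of $W_i/\sqrt{f_i}$ tends to the standard normal law as $J\to\infty$, uniformly. This is the martingale central limit theorem [HH, Corollary 3.1]: the normalized increments are at most $B2^{-j/2}\theta^{-1/2}\to0$, and their conditional variances have sum tending to $1$ in probability.

In particular, $\mathbb E[(W_i)_+^3\mid\mathcal H_{i-2^j}]\ge cf_i^{3/2}$ on these windows. By (4.7), steady windows with $f_i>\theta^{-2}$ contribute at most $C\theta$ to $\bar f$. Also by (4.7), windows in $(0,M]$ with $f_i\le\theta^{-2}$ and $\mathbb E[Y_j(im_0)\mid\mathcal H_{i-2^j}]>\theta^{-3}$ contribute at most $C\theta$. Windows with $f_i<\theta$ contribute at most $2\theta$.

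*Step 4: the remaining windows.* These are steady, have $\theta\le f_i\le\theta^{-2}$, and satisfy $\mathbb E[Y_j(im_0)\mid\mathcal H_{i-2^j}]\le\theta^{-3}$. Let $t\ge\theta^{-3}$ be an integer, and let $C_3$ be a large absolute constant. For $J$ large in terms of $t$ and $\theta$, normal approximation gives
$$\mathbb P(W_i<-C_3t\mid\mathcal H_{i-2^j})\ge ce^{-C_3^2t^2/\theta}.$$
By (4.5), the same probability is at most
$$2e^{-t^3}+o(1)+\mathbb P(\mathrm{error}>1\mid\mathcal H_{i-2^j}).$$
Choose $t=t(\theta)$ so that $2e^{-t^3}$ is less than a third of the lower bound. For large $n$, the last conditional probability must then be at least some $c_\theta>0$. By Markov's inequality, this has probability at most $C_\theta M^{-7}$.

Altogether, $\bar f\le C\theta$ once $J$, and then $n$, are large enough. Since $\theta$ was arbitrary, the proposition follows. ∎

## 5. Induction on scales

For dyadic $n\ge2$, put $\Sigma_n=\|V_n-2\mathbb EV_{n/2}\|_\psi$.

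**Proposition 5.1.** *For every $\Theta>0$ there are $\chi_0<1/2$ and $n_0$ such that (Fluc), with $\chi\ge\chi_0$ and $n\ge n_0$, implies $\Sigma_n\le s_n/\Theta$.*

*Proof.* Let $U=(G_n-2\mathbb EG_{n/2})/s_n$. By Lemma 3.2,
$$\mathbb Ee^{\Theta|U|}\le1+\Theta\|U\|_2\|e^{\Theta|U|}\|_2\le1+C_\Theta\|U\|_2 .$$
The variance of $U$ is small by Proposition 4.1, and $\mathbb EU\ge0$ by (2.1). It remains to show that $\mathbb EU\le11\varepsilon$ for any prescribed $\varepsilon>0$.

Put $\delta=\varepsilon s_n$ and $u=Ds_n$, with $D$ a large absolute constant. With probability at least $0.9$, confinement keeps an optimal path for $G_n$ in $\{|r|\le5nu,\ |w|\le4u\}$.

Choose a dyadic $R=R(\varepsilon)$ and put $m'=n/R$. For large $R$, Lemma 3.1 shows that with probability at least $0.9$ all states at time $n/2$ with $|r|\le10nu$ and $|w|\le10u$ have deviation at most $\delta$ over the next $m'$ steps. For large $n$, the position error is at most $m'\delta/4$ with probability at least $0.9$.

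Take a net of this region with meshes $m'\delta$ and $\delta$. Its size is bounded in terms of $\varepsilon$. By Proposition 4.1 at the scales $n$ and $n/2$, the following hold together with probability at least $0.9$:

* $G_n\ge\mathbb EG_n-\delta$;
* $G_{n/2}$ and its copies based at all net states are at most $\mathbb EG_{n/2}+\delta$.

On the intersection of these events, Step 1 of Lemma 3.1, with $x=x_1=n/2$, joins the optimal path to a net state that is faster by at most $8\delta$. Hence $\mathbb EG_n-\delta\le2\mathbb EG_{n/2}+10\delta$. ∎

**Theorem 5.2.** *There are absolute constants $\chi\in[0.49,1/2)$ and $A\ge1$ such that, for every $\lambda$, some $\rho_*\in[0,1]$ satisfies $\|V_m-\rho_*m\|_\psi\le Am^\chi$ for all $m\ge1$.*

*Proof.* Suppose that $\Sigma_m\le A_0m^\chi$ for all dyadic $m\le n$, where $A_0\ge1$. Put $\rho=\mathbb EV_n/n$. Telescoping the bound $|\mathbb EV_m-2\mathbb EV_{m/2}|\le\Sigma_m$ gives $\|G_m\|_\psi\le CA_0m^\chi$ for dyadic $m\le n$.

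For general $m\le n$, apply (2.1) along the binary expansion of $m$ to bound the lower tail. Then apply (2.1) to $m$ and the next dyadic integer to bound the upper tail. Thus (Fluc) holds with $A=C_*A_0$, for an absolute constant $C_*$.

Take $\chi=\max(\chi_0,0.49)$ and $n_0$ from Proposition 5.1 with $\Theta=2C_*$. Suppose $n$ maximizes $\Sigma_m/m^\chi$ over dyadic $m\le N$, and the maximum $A_0$ is at least $1$. If $n\ge n_0$, then $\Sigma_n\le A_0n^\chi/2$, a contradiction. As $\Sigma_m\le Cm$, it follows that $\sup_m\Sigma_m/m^\chi$ is bounded by an absolute constant.

So $\mathbb EV_n/n$ converges along dyadic $n$ to some $\rho_*$. Repeating the first two paragraphs with $\rho=\rho_*$ finishes the proof. ∎

## 6. The stationary state

Take $\rho=\rho_*$, so that (Fluc) holds for all dyadic $n$. From now on $n$ denotes the length of the system and is arbitrary.

Apply Proposition 2.2 at time $0$, with $h_0=0$ and $k_i=\lfloor\rho i\rfloor-i$. It turns $1$-stable tracks into paths in an environment with the same law. The true track becomes the *true path*. It starts at one of the states $(0,0),\dots,(0,n)$ and satisfies
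$$w_{x+L}-w_x=N((x,x+L])-\rho L .$$

Call a path *tight* if all its $\eta_i$ lie in $\{0,1\}$. The true path is tight. Let $\mathcal R_y(z)$ be the set of states reached after $y$ steps by tight paths starting exactly at $z$. Their velocity changes by at most $1$ per step, so Lemma 2.4 gives
$$\mathbb P\Big(\max_{y\le k}|\mathcal R_y(z)|>Ck^2W\Big)\le Ce^{-cW},\qquad W\ge k\ge20.\tag{6.1}$$

Given $L$, let $m\in[2L,4L)$ be dyadic, and let $u=tL^\chi$ with $t\ge2000$. Call a state at time $x$ *good* if the copy of $\mathcal E_m(u)\cap\mathcal K(m,100u,u/100)$ based there holds, and *bad* otherwise. This depends only on the sites in $(x,x+m]$. A given state is bad with probability at most $Ce^{-ct}$.

**Lemma 6.1.** *If $x+m\le n$ and the true path is in a good state at time $x$, then $|N((x,x+L])-\rho L|\le12u$.*

*Proof.* Shift this state to the origin. Then $w_L\le u$. Suppose that $w_L<-12u$. By confinement, the true path has velocities at most $u$ on $[0,L)$ and at most $-10u$ on $[L,2L)$. Hence $r_{2L}\le-8Lu$.

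Some path from $(0,-1)$ has velocities at least $-u-1$, and so has position at least $-3Lu$ at time $2L$. Switch from it to the true path, and prepend the true path before time $x$. We obtain a $1$-stable track with the same boundary values and a smaller $l_{x+1}$. This contradicts Lemma 2.1. ∎

*Proof of Theorem 1.1.* We may assume $n\ge16$. Splitting $I$ into at most $16$ intervals, we may also assume $L=|I|\le n/8$. By the reflection symmetry of $\pi_n$, we may then take $I=(x,x+L]$ with $x+4L\le n$.

The state of the true path at time $x$ belongs to $\bigcup_{0\le v\le n}\mathcal R_x((0,v))$. This set is $\mathcal F_x$-measurable, and by (6.1) its expected size is at most $Cn^4$. So it contains a bad state with probability at most $Cn^4e^{-ct}$. Lemma 6.1 gives the theorem with $\rho_*$ in place of $\rho_c$.

In particular, $\mathbb EN([1,n])/n\to\rho_*$. Hence $\rho_*=\rho_c$ by [HJJ]. ∎

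*Proof of Theorem 1.2.* Fix $\alpha\in(2\chi,1)$. We may assume that $L$ is large. If $n\le L^4$, the result follows from Theorem 1.1, so let $n>L^4$. Take $t=C\log L$, large enough that a given state is bad with probability at most $L^{-100}$.

We claim that the expected number of times $x\le n-m$ at which the true path is in a bad state is at most $Cn/L^2$.

Put $k=L^3m$. For a state $z$, let $B(z)$ count the integers $0\le j<L^3$ such that $\mathcal R_{jm}(z)$ contains a bad state. Let $B'(z)$ count only those $j$ for which also $|\mathcal R_{jm}(z)|\le Ck^3$.

Given the first $jm$ sites, the index $j$ contributes to $B'$ with probability at most $L^{-80}$. Whether it does is decided by the next $m$ sites. Thus $\mathbb Ee^{2B'}\le2$. By (6.1), $\mathbb P(B\ne B')\le Ce^{-ck}\le e^{-2L^3}$, so $\mathbb Ee^{2B}\le3$. Cauchy–Schwarz and (6.1) give
$$\mathbb E\big[\,|\mathcal R_k(z)|\,e^{B(z)}\big]\le L^C.\tag{6.2}$$

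Fix $0\le x_0<m$. Let $H$ count the times $x\le n-m$ with $x\equiv x_0\pmod m$ at which the true path is in a bad state. Extend the true path beyond $n$ as a tight path, and sum over its possible states at the times $x_0,\ x_0+k,\ x_0+2k,\dots$. Successive blocks are independent, so (6.1) and (6.2) give
$$\mathbb Ee^H\le Cn^4L^{C\lceil n/k\rceil}.$$
By Jensen's inequality, $\mathbb EH\le C\log n+C(n/k)\log L$. Summing over $x_0$ and using $n>L^4$ proves the claim.

Apply Lemma 6.1 at good times, and the trivial bound $L$ at bad times:
$$\sum_{x=0}^{n-m}\mathbb E\big(N((x,x+L])-\rho_cL\big)^2\le Cnu^2+L^2\cdot\frac{Cn}{L^2}\le CnL^\alpha .$$
The remaining windows are reflections of windows in this sum. ∎

## 7. Open questions and extensions

**7.1. The exponent.** The prediction of [GDM] suggests that Theorem 1.2 holds with $\alpha=1/2$. Our $\alpha$ is very close to $1$. An explicit upper bound, and a polynomial lower bound on the variance, would both be of interest.

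**7.2. Fixed windows.** For a prescribed window of length $L$, Theorem 1.1 gives variance $O(L^{2\chi}\log^2n)$. Can the dependence on $n$ be removed without averaging? This is related to the existence of $\pi$.

**7.3. Higher dimensions.** The left-to-right construction and the switching lemma are specific to the line. Our argument does not decide whether the stationary state is hyperuniform in dimensions two and three.
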